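\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\NN}{\mathcal N}
\newcommand{\VV}{\mathcal V}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\SLE}{\mathrm{SLE}}

\begin{document}

\title[A Lee--Yang theorem for $\beta$-ensembles]{A Lee--Yang theorem and determinantal laws for the eigenvalues of $\beta$-ensembles with arbitrary weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $\beta=2$, the laws of the largest eigenvalues of the generalized Cauchy ensemble are given by a Fredholm determinant. We show that much of this structure survives for every real $\beta\geq1$ and every weight on the line. Our main theorem states that $\E\exp\sum_j\varphi(\lambda_j)$ does not vanish if the total variation of $\Im\varphi$ around the projective line is less than $2\pi$. This constant is optimal. It follows that the numbers of eigenvalues in three complementary arcs have a determinantal joint law, that the number of eigenvalues in an interval is a sum of independent Bernoulli variables, and that the mean characteristic polynomial has real zeros. Every linear statistic of bounded variation satisfies Bernstein and Berry--Esseen inequalities with universal constants, so it is asymptotically Gaussian as soon as its variance diverges. The proof rests on a new correlation inequality for two copies of the ensemble, obtained from the level lines of the Gaussian free field.
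\end{abstract}

\maketitle

\section{Introduction and results}

Let $\beta>0$, let $N\geq1$, and let $\mu$ be a $\sigma$-finite Borel measure on $\R$. The \emph{$\beta$-ensemble with weight $\mu$} is the probability measure
\begin{equation}\label{ens}
\mathrm{const}\cdot\prod_{1\leq j<k\leq N}|x_j-x_k|^\beta\prod_{j=1}^N\mu(dx_j).
\end{equation}
We assume only that it can be normalized. We call its points eigenvalues and order them as $\lambda_1>\dots>\lambda_N$. The number of eigenvalues in a set $A$ is denoted by $\NN(A)$. The choice
\begin{equation}\label{cauchy}
\mu(dx)=(1+ix)^{-s-1-\beta(N-1)/2}(1-ix)^{-\bar s-1-\beta(N-1)/2}\,dx,\qquad \Re s>-1/2,
\end{equation}
gives the generalized Cauchy, or Hua--Pickrell, $\beta$-ensemble. Other choices give the Gaussian, Laguerre and Jacobi ensembles, and the log-gas in an arbitrary potential.

When $\beta=2$ the eigenvalues form a determinantal process, and
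\begin{equation}\label{fred}
\E\,(1-\xi)^{\NN(I)}=\det(1-\xi K_I)
\end{equation}
for a self-adjoint operator $0\leq K_I\leq1$. With $I=(t,\infty)$, this formula encodes the law of each $\lambda_k$. Najnudel, Nikeghbali and Rubin \cite{NNR} combined it with the kernel of Borodin and Olshanski \cite{BO} to show that, for the weight \eqref{cauchy}, the law of $\lambda_1/N$ converges at rate $1/N$ to a limit governed by a Painlev\'e V equation. The determinantal structure also yields results that need no asymptotic analysis and no assumption on $\mu$. The variable $\NN(I)$ is a sum of independent Bernoulli variables \cite{HKPV}. It satisfies a central and a local limit theorem whenever its variance diverges \cite{CL,FL}, and the central limit theorem extends to general linear statistics \cite{So}. By Heine's formula, $\E\prod_j(t-\lambda_j)$ is an orthogonal polynomial, so its zeros are real.

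For general $\beta$ no kernel is available. The scaling limits are described by random differential operators \cite{RR,RRV,VV}; for the weight \eqref{cauchy}, see \cite{AN,LV}. Gaussian fluctuations of the counting function are known for the circular ensemble \cite{Ki,FTW} and for regular one-cut potentials \cite{BMP}. Finer information has recently been obtained for the circular ensemble \cite{CMNN} and the $\mathrm{Sine}_\beta$ process \cite{BSZ}. These results all depend on a special weight or on a regular potential. It is natural to ask whether \eqref{fred} and its consequences are specific to $\beta=2$. We show that they hold for all $\beta\geq1$ and all weights.

\subsection*{Statement of the main results}

We regard $\R$ as a subset of the circle $\R\cup\{\infty\}$. An \emph{arc} is an interval or the complement of an interval. The \emph{cyclic variation} of $\theta:\R\to\R$ is
$$\VV(\theta)=\sup\sum_{i=1}^n|\theta(x_{i+1})-\theta(x_i)|,$$
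where the supremum is over all $n$ and all $x_1<\dots<x_n$, with $x_{n+1}=x_1$. It is at most twice the usual total variation, and it equals $2$ for the indicator of a nonempty proper arc.

\begin{theorem}\label{main}
Let $\beta\geq1$. For every $N$, every weight $\mu$, and every bounded Borel function $\varphi:\R\to\C$ with $\VV(\Im\varphi)<2\pi$,
$$\E\exp\Big(\sum_{j=1}^N\varphi(\lambda_j)\Big)\neq0.$$
\end{theorem}

The first group of consequences concerns \eqref{fred} and Heine's formula.

\begin{theorem}\label{det}
Let $\beta\geq1$, and let $N$ and $\mu$ be arbitrary.

\textup{(a)} If the arcs $I_1,I_2,I_3$ partition $\R$, there are real symmetric positive semidefinite $N\times N$ matrices $K_1,K_2,K_3$, whose sum is the identity, such that
$$\E\big[z_1^{\NN(I_1)}z_2^{\NN(I_2)}z_3^{\NN(I_3)}\big]=\det(z_1K_1+z_2K_2+z_3K_3).$$
In particular, \eqref{fred} holds for every interval $I$ with a symmetric matrix $0\leq K_I\leq1$, and $\NN(I)$ is distributed as a sum of $N$ independent Bernoulli variables.

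\textup{(b)} There are independent random variables $Y_1,\dots,Y_N$ such that, for each $k$, the eigenvalue $\lambda_k$ has the same law as the $k$-th largest of $Y_1,\dots,Y_N$.

\textup{(c)} If $\E\prod_j(1+|\lambda_j|)<\infty$, then all the zeros of $\E\prod_j(t-\lambda_j)$ are real.
\end{theorem}

\begin{remark}
The constant $2\pi$ in Theorem \ref{main} cannot be improved for any $\beta\geq1$. If $\NN(I)$ is not deterministic, then by (a) the polynomial $\E z^{\NN(I)}$ has a zero $z=-e^u$, and $\varphi=(u+i\pi)1_I$ has $\VV(\Im\varphi)=2\pi$. We show in Section \ref{circle} that, for every $\beta>2$, part (a) fails for four arcs and \eqref{fred} fails for a union of two intervals. The matrices in (a) depend on the arcs, and our proof does not make them explicit.
\end{remark}

The second group of consequences concerns fluctuations. It extends the central limit theorem of Costin, Lebowitz and Soshnikov, for test functions of bounded variation, to all $\beta\geq1$. We write $\Phi$ for the standard normal distribution function.

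\begin{theorem}\label{clt}
Let $\beta\geq1$, and let $N$ and $\mu$ be arbitrary. Let $\varphi$ be real with $\VV(\varphi)\leq V$, where $0<V<\infty$. Put $X=\sum_j\varphi(\lambda_j)$. There are $c\in\R$ and a finite positive measure $\nu$ on $(0,1)$ such that
\begin{equation}\label{rep}
\log\E e^{zX}=cz+\int\log\big(1-p+pe^{zV/2}\big)\,\nu(dp),\qquad|\Im z|<2\pi/V.
\end{equation}
For all $u>0$,
\begin{equation}\label{bern}
\PP(|X-\E X|\geq u)\leq2\exp\Big(-\frac{u^2}{2\Var X+Vu/3}\Big).
\end{equation}
If $\Var X>0$, then, with an absolute constant $C$,
\begin{equation}\label{be}
\sup_{x\in\R}\Big|\PP\Big(\frac{X-\E X}{\sqrt{\Var X}}\leq x\Big)-\Phi(x)\Big|\leq\frac{CV}{\sqrt{\Var X}}.
\end{equation}
\end{theorem}

For example, in the setting of \cite{BMP} the number of eigenvalues above a point of the bulk has Gaussian fluctuations of order $\sqrt{\log N}$. The bound \eqref{be} adds the rate $O((\log N)^{-1/2})$. Since nothing depends on $N$ or $\mu$, the results also pass to scaling limits.

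\begin{corollary}\label{lim}
Let $X_N=\sum_j\varphi_N(\lambda_j)$ be real linear statistics of $\beta$-ensembles with $\beta\geq1$ and weights $\mu_N$. Suppose that $\VV(\varphi_N)\leq V$ and that $X_N$ converges in law to $X$. Then $\E e^{zX}$ is entire and has no zero in $|\Im z|<2\pi/V$, and $X$ satisfies \eqref{bern} and \eqref{be}. If the $\varphi_N$ are indicators of intervals, then
\begin{equation}\label{LP}
\E\,(1-\xi)^X=e^{-\gamma\xi}\prod_{k\geq1}(1-\xi p_k),\qquad\gamma\geq0,\quad p_k\in[0,1],\quad\sum_kp_k<\infty.
\end{equation}
\end{corollary}

\begin{remark}
The corollary applies to the limit of $\NN((Nt,\infty))$, $t>0$, in the generalized Cauchy $\beta$-ensemble \cite{AN,LV}. It also applies to the $\mathrm{Sine}_\beta$, $\mathrm{Airy}_\beta$ and hard edge processes. If $\gamma>0$, then $\PP(X\geq n)\geq e^{-\gamma}\gamma^n/n!$. Hence $\gamma=0$ for $\mathrm{Sine}_\beta$, by the overcrowding estimate of \cite{HV}. We do not exclude the Poisson factor in general.
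\end{remark}

All these results come from the following correlation inequality.

\begin{theorem}\label{corr}
Let $\beta\geq1$ and $x_1<\dots<x_{2n}$. For every $A\subset\{1,\dots,2n\}$,
\begin{equation}\label{ineq}
\sum_{\substack{\sigma\in\{\pm1\}^{2n}\\ \sigma_1+\dots+\sigma_{2n}=0}}\ \prod_{i\in A}\big((-1)^i\sigma_i\big)\prod_{k<l}(x_l-x_k)^{\beta\sigma_k\sigma_l/2}\geq0.
\end{equation}
\end{theorem}

\begin{remark}
For $n=2$ and $A=\{1,3\}$, the sum is a positive multiple of $1-r^\beta-(1-r)^\beta$, where $r\in(0,1)$ is a cross-ratio. So Theorem \ref{corr} is false for $\beta<1$, and this paper makes no claim about that range.
\end{remark}

We now describe the method and its sources. Take two independent copies of the ensemble and condition on their union. The spin $\sigma_i$ records which copy contains the $i$-th point, and the spins are distributed according to the weights in \eqref{ineq}. This use of duplicate variables goes back to Ginibre \cite{Gi}. In the variables $(-1)^i\sigma_i$ the couplings have both signs, so Griffiths' inequality does not apply directly.

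For $\beta=1$, the weight is known to be a positive combination of indicators of non-crossing pairings. This can be seen through Temperley--Lieb immanants \cite{RS} or through level lines of the free field \cite{PW}. Multiplying such expansions proves \eqref{ineq} for integer $\beta$. Our new step treats real $\beta$. We split each charge $\sqrt\beta\,\sigma_i$ into a unit charge, which emits a level line, and two charges which stay on either side of that line. Once all the lines are drawn, the remaining charges interact ferromagnetically.

Inequality \eqref{ineq} fixes the sign of a Rayleigh difference, in the sense of \cite{Br}, at the two ends of an arc. This gives real zeros for a single arc. The analytic disc argument behind Bochner's tube theorem then gives Theorem \ref{main}. Theorem \ref{det} uses the solution of the Lax conjecture \cite{HVi,LPR}. Theorem \ref{clt} uses a reflection argument of the kind found in \cite{MS,EF}.

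The closest earlier results concern the classical values of $\beta$. For $\beta=2$, Theorem \ref{main} follows from the Cauchy--Binet formula. For $\beta=1$, it follows from Purbhoo's theorem on the totally nonnegative Grassmannian \cite{Pu}. In both cases it suffices that $\Im\varphi$ take its values in a closed interval of length less than $\pi$. That condition is not sufficient when $\beta>2$. For $\beta=4$, limit theorems for counts were obtained from Pfaffian formulas in \cite{Ka,FL}.

\section{Proof of Theorems \ref{corr} and \ref{main}}

We first recall a result on level lines and prove two lemmas. We then prove Theorem \ref{corr}, deduce that the generating function of a single arc has real zeros, and finally pass to general functions $\varphi$.

\subsection{Level lines}

Let $y_0,\dots,y_m$ be distinct real numbers, listed in the order in which they are met when one goes round $\R\cup\{\infty\}$ in the positive direction. Let $\rho_1,\dots,\rho_m$ be real. The process $\SLE_4(\rho)$ is the chordal Loewner chain $(g_t)$ in the upper half-plane $\HH$ with driving function $y_0(t)$, where $y_k(0)=y_k$ and
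\begin{equation}\label{sde}
dy_0(t)=2\,db_t+\sum_{k=1}^m\frac{\rho_k\,dt}{y_0(t)-y_k(t)},\qquad dy_k(t)=\frac{2\,dt}{y_k(t)-y_0(t)}\quad(k\geq1).
\end{equation}
Here $b$ is a standard Brownian motion, and $y_k(t)=g_t(y_k)$ for $k\geq1$. We stop the process at the first time $T$ at which $y_0(t)$ meets another $y_k(t)$.

\begin{theorem}\label{sle}
Put $r_0=0$ and $r_k=\rho_1+\dots+\rho_k$. Suppose that $r_m=-2$ and that no $r_k$ lies in $(-2,0)$. Then, almost surely, $T<\infty$ and the chain is generated by a continuous simple curve $\eta:[0,T]\to\overline\HH$ with $\eta(0)=y_0$ and $\eta((0,T))\subset\HH$. Moreover, $\eta(T)=y_j$ for an index $j$ such that $r_{j-1}\geq0$ and $r_j\leq-2$.
\end{theorem}

This is the standard description of a level line of the Gaussian free field \cite{SS}. The boundary value between $y_k$ and $y_{k+1}$ is $1+r_k$, in units of half the height gap, so the hypothesis says that the boundary values avoid $(-1,1)$. For the continuity and the boundary behavior, see \cite[Theorem 1.1.3 and Section 2]{WW} and \cite[Lemma 15]{Du}. The condition $r_m=-2$ makes the process M\"obius invariant \cite{SW}, so $\infty$ is an ordinary boundary point.

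\subsection{Some technical lemmas}

A function of finitely many variables $\tau_B\in\{\pm1\}$ is \emph{positive definite} if it is a linear combination, with nonnegative coefficients, of the monomials $\prod_{B\in A}\tau_B$. Equivalently, its sum against each monomial is nonnegative. This class is closed under products, averages and limits. It contains $1_{\{\tau_B=\tau_{B'}\}}=(1+\tau_B\tau_{B'})/2$, and it contains $e^{J\tau_B\tau_{B'}}$ for $J\geq0$.

By continuity it suffices to prove Theorem \ref{corr} for $\beta>1$. We set
$$q=(\sqrt\beta-1)/2>0.$$

A \emph{necklace} is a finite set of real points, divided into blocks of cyclically consecutive points. Each block is a \emph{pair} or a \emph{triple}, and the number of triples is even. Each block $B$ has a fixed sign $\varepsilon_B$. The next block in the positive direction has sign $\varepsilon_B$ if $B$ is a pair, and $-\varepsilon_B$ if $B$ is a triple.

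Given spins $\tau_B\in\{\pm1\}$, we place on the points of $B$, in the positive direction, the charges
$$\varepsilon_B\tau_B\,(q,1,q)\quad\text{for a triple},\qquad\varepsilon_B\tau_B\,(q,-q)\quad\text{for a pair}.$$
Let $c_k$ be the charge at the point $y_k$. We call $\tau$ \emph{neutral} if $\sum_kc_k=0$. We put
\begin{equation}\label{Z}
Z(\tau)=\prod_{k<l}|y_k-y_l|^{c_kc_l/2}\quad\text{if $\tau$ is neutral},\qquad Z(\tau)=0\quad\text{otherwise}.
\end{equation}

A M\"obius automorphism $h$ of $\HH$ multiplies $Z$ by $\prod_kh'(y_k)^{-c_k^2/4}$, which does not depend on $\tau$. So $Z$ is defined, up to a positive constant, for a necklace on the boundary of any Jordan domain.

In the next two lemmas, $y_0$ is the middle point of a triple $B$, and the other points $y_1,\dots,y_m$ are listed in the positive direction.

\begin{lemma}\label{ends}
Let $\tau$ be neutral and let $\rho_k=2c_0c_k$. Then the hypotheses of Theorem \ref{sle} hold. If $r_{j-1}\geq0$ and $r_j\leq-2$, then $y_j$ is the middle point of a triple $B'$ with $\varepsilon_{B'}=-\varepsilon_B$, and
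\begin{equation}\label{compat}
\tau_{B'}=\tau_B,\qquad c_1+\dots+c_{j-1}=0,\qquad c_{j+1}+\dots+c_m=0.
\end{equation}
\end{lemma}

\begin{proof}
Neutrality gives $r_m=-2c_0^2=-2$. Let $\ell_k$ be the sum of $c_0c_i$ over the middle points $y_i$ of triples with $1\leq i\leq k$. A pair has total charge $0$, and a triple has total charge $\pm\sqrt\beta$. Hence $r_k/2=\ell_k\sqrt\beta+q$ if $y_k$ is the last point of a block. Otherwise $r_k/2=\ell_k\sqrt\beta+q\pm q$. Since $2q-\sqrt\beta=-1$, we get $r_k\geq0$ when $\ell_k\geq0$, and $r_k\leq-2$ when $\ell_k\leq-1$.

Suppose that $r_{j-1}\geq0$ and $r_j\leq-2$. Then $\ell_{j-1}=0$ and $\ell_j=-1$. So $y_j$ is the middle point of a triple $B'$, and $c_j=-c_0$. Then $r_j=r_{j-1}-2$, which forces $r_{j-1}=0$. This gives the two sums in \eqref{compat}. Since $\ell_{j-1}=0$, an even number of triples lie between $B$ and $B'$. Therefore $\varepsilon_{B'}=-\varepsilon_B$, and $c_j=-c_0$ gives $\tau_{B'}=\tau_B$.
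\end{proof}

Let $\eta$ be a simple curve in $\HH$ from $y_0$ to the middle point $y_j$ of a triple $B'$ with $\varepsilon_{B'}=-\varepsilon_B$. It cuts $\HH$ into two Jordan domains $\Omega_R$ and $\Omega_L$. Their boundaries carry the points $R=\{y_1,\dots,y_{j-1}\}$ and $L=\{y_{j+1},\dots,y_m\}$ respectively.

On $\partial\Omega_R$, the points $(y_{j-1},y_1)$ are consecutive, with the curve between them. When $\tau_{B'}=\tau_B$, their charges are $-\varepsilon_B\tau_B(q,-q)$. We make them a pair with sign $-\varepsilon_B$ and spin $\tau_B$. Together with the blocks between $B$ and $B'$, this pair forms a necklace. In the same way, $(y_m,y_{j+1})$ becomes a pair on $\partial\Omega_L$ with sign $\varepsilon_B$ and spin $\tau_B$, and $L$ becomes a necklace.

Let $Z^R_\eta$ and $Z^L_\eta$ be the functions \eqref{Z} of these two necklaces. Each has fewer triples than the original one. For $t<T$, let $Z_t(\tau)$ be \eqref{Z} evaluated at the points $y_k(t)$ of the Loewner chain of $\eta$.

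\begin{lemma}\label{split}
If $\tau$ and $\tau'$ both satisfy \eqref{compat}, then
$$\lim_{t\uparrow T}\frac{Z_t(\tau)}{Z_t(\tau')}=\frac{Z^R_\eta(\tau)Z^L_\eta(\tau)}{Z^R_\eta(\tau')Z^L_\eta(\tau')}.$$
\end{lemma}

\begin{proof}
The three families $R$, $L$ and $\{y_0,y_j\}$ each have total charge zero. The factor $|y_0(t)-y_j(t)|^{-1/2}$ is the same for $\tau$ and $\tau'$.

Consider the factors in which both points belong to $R$. Their ratio for $\tau$ and $\tau'$ is M\"obius invariant, so it can be computed with any conformal map from $D_t=\HH\setminus\eta([0,t])$ onto $\HH$. Normalize these maps at a point of $\Omega_R$. By Carath\'eodory's kernel theorem they converge to a conformal map of $\Omega_R$. By Schwarz reflection the convergence also holds at the points of $R$. The ratio therefore tends to $Z^R_\eta(\tau)/Z^R_\eta(\tau')$. The same argument applies to $L$.

It remains to show that the interaction of $R$ with the other points tends to $1$, and likewise the interaction of $L$ with $\{y_0,y_j\}$. Take two families $(u_k)$ and $(v_l)$, each of total charge zero, and fix a point $u_*$ in the first and a point $v_*$ in the second. Then
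\begin{equation}\label{cr}
\prod_{k,l}|u_k-v_l|^{c_kc_l/2}=\prod_{k,l}\left(\frac{|u_k-v_l|\,|u_*-v_*|}{|u_k-v_*|\,|u_*-v_l|}\right)^{c_kc_l/2}.
\end{equation}
These cross-ratios tend to $1$ if the two families lie on boundary arcs whose extremal distance tends to infinity.

Let $\alpha$ be the boundary arc of $D_t$ from $y_1$ to $y_{j-1}$. Let $\alpha_t'$ be the boundary arc that runs from $y_j$ through $L$ to the tip $\eta(t)$. Any path in $D_t$ from $\alpha$ to $\alpha_t'$ leaves $\Omega_R$, so its closure meets $\eta([t,T])$. This set shrinks to the point $y_j\notin\alpha$. Hence the extremal distance between $\alpha$ and $\alpha'_t$ in $D_t$ tends to infinity, and \eqref{cr} tends to $1$. The argument for $L$ is symmetric.
\end{proof}

\subsection{Proof of Theorem \ref{corr}}

\begin{proposition}\label{neck}
For every necklace, the function $Z$ is positive definite.
\end{proposition}

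\begin{proof}
We use induction on the number of triples. Suppose first that there are none. Then all the signs $\varepsilon_B$ are equal and every $\tau$ is neutral. We may assume that $\infty$ lies between two blocks. Two pairs $B=(u_1,u_2)$ and $B'=(u_3,u_4)$, with $u_1<u_2<u_3<u_4$, contribute the factor $e^{J\tau_B\tau_{B'}}$, where
$$J=\frac{q^2}2\log\frac{(u_3-u_1)(u_4-u_2)}{(u_4-u_1)(u_3-u_2)}>0.$$
The factors inside a pair are constant. So $Z$ is positive definite.

Now let $y_0$ be the middle point of a triple $B$. Choose $\tau$ at random with probability proportional to $Z(\tau)$. Given $\tau$, run \eqref{sde} with $\rho_k=2c_0c_k$. By Lemma \ref{ends} and Theorem \ref{sle}, this produces a curve $\eta$. We shall compute the conditional law of $\tau$ given $\eta$.

Let $\mathbb Q$ be the law under which $y_0(t)=y_0+2b_t$. For neutral $\tau$, put
$$M_t(\tau)=Z_t(\tau)\prod_{k=1}^mg_t'(y_k)^{c_k^2/4},\qquad d_k=y_k(t)-y_0(t).$$
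Under $\mathbb Q$, for distinct $k,l\geq1$,
$$d\log|d_k|=-\frac{2\,db_t}{d_k},\qquad d\log g_t'(y_k)=-\frac{2\,dt}{d_k^2},\qquad d\log|y_k(t)-y_l(t)|=-\frac{2\,dt}{d_kd_l}.$$
Therefore
$$d\log M_t(\tau)=-a_t\,db_t-\tfrac12a_t^2\,dt,\qquad a_t=\sum_{k=1}^m\frac{c_0c_k}{d_k}.$$

Let $T_n$ be the first time at which $t\geq n$ or $\min_k|d_k|\leq1/n$. The process $a_t$ is bounded up to $T_n$. By Girsanov's theorem, the law of \eqref{sde} up to $T_n$, given $\tau$, has density $M_{T_n}(\tau)/Z(\tau)$ with respect to $\mathbb Q$. The numbers $c_k^2$ do not depend on $\tau$. Bayes' formula thus gives
$$\PP\big(\tau\mid\eta|_{[0,T_n]}\big)=\frac{Z_{T_n}(\tau)}{\sum_{\tau'}Z_{T_n}(\tau')}.$$
As $n\to\infty$, we have $T_n\uparrow T$, and the left side converges almost surely to $\PP(\tau\mid\eta)$.

By Lemma \ref{ends}, the curve ends at the middle point $y_j$ of a triple $B'$ with $\varepsilon_{B'}=-\varepsilon_B$, and the chosen spins satisfy \eqref{compat}. Hence, almost surely, $\PP(\tau\mid\eta)=0$ for every $\tau$ that violates \eqref{compat}. Lemma \ref{split} determines the ratios of the remaining probabilities. We obtain
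$$\PP(\tau\mid\eta)=C(\eta)\,1_{\{\tau_B=\tau_{B'}\}}\,Z^R_\eta(\tau)\,Z^L_\eta(\tau),\qquad C(\eta)>0.$$
By the induction hypothesis this is a positive definite function of $\tau$. Its expectation over $\eta$ is $Z(\tau)/\sum_{\tau'}Z(\tau')$, so $Z$ is positive definite.
\end{proof}

To prove Theorem \ref{corr}, apply the proposition to the triples $(x_i-\delta,x_i,x_i+\delta)$ with signs $\varepsilon_i=(-1)^i$, and put $\sigma_i=(-1)^i\tau_i$. The factors inside each triple do not depend on $\tau$, and we divide by them. The $i$-th triple has total charge $\sqrt\beta\,\sigma_i$. As $\delta\to0$, what remains converges to
$$1_{\{\sum_i\sigma_i=0\}}\prod_{k<l}(x_l-x_k)^{\beta\sigma_k\sigma_l/2}.$$
This function of $\tau$ is therefore positive definite, which is \eqref{ineq}. \qed

\subsection{The zeros for a single arc}

For a finite set $S\subset\R$, let $\Delta(S)$ be the product of $(y-x)^\beta$ over $x<y$ in $S$. Let $E\subset\R$ be finite, with $|E|\geq N$ and weights $w_x>0$, and write $w^S=\prod_{x\in S}w_x$. Let $I$ be the intersection of $E$ with an arc, and let $J=E\setminus I$.

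\begin{proposition}\label{arc}
For $\beta\geq1$, all the zeros of the polynomial
$$P(z)=\sum_{S\subset E,\ |S|=N}\Delta(S)\,w^Sz^{|S\cap I|}$$
lie in $(-\infty,0]$.
\end{proposition}

\begin{proof}
We may assume that $|I|\geq N$ and $|J|\geq N$. The general case follows from Hurwitz's theorem, by adding points whose weights tend to zero.

Choose real points $a,b\notin E$, one in each of the two gaps that separate $I$ from $J$ on the circle. For $A\subset\{a,b\}$, put
$$P_A(z)=\sum_{S\subset E,\ |S|=N-|A|}\Delta(S\cup A)\,w^Sz^{|S\cap I|}.$$
We claim that
\begin{equation}\label{ray}
P_a(z)P_b(z)-P(z)P_{ab}(z)>0\qquad\text{for all }z<0.
\end{equation}

The left side is a sum over ordered pairs $(S,S')$ of $N$-element subsets of $E\cup\{a,b\}$ such that $a\in S\setminus S'$ and $b$ belongs to exactly one of $S,S'$. The term has a plus sign if $b\in S'$ and a minus sign if $b\in S$.

Fix the intersection $D=S\cap S'$ and the symmetric difference $U=\{u_1<\dots<u_{2n}\}$ of $S$ and $S'$. Say $a=u_i$ and $b=u_j$. Put $\sigma_k=1$ if $u_k\in S$, and $\sigma_k=-1$ if $u_k\in S'$. Then $\sigma$ ranges over the sign vectors with sum zero and $\sigma_i=1$. In $\Delta(S)\Delta(S')$, the difference $u_l-u_k$ appears with exponent $\beta(1+\sigma_k\sigma_l)/2$, and the factors involving $D$ do not depend on $\sigma$. So the term indexed by $(S,S')$ equals
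$$C(D,U)\,(-1)^{|U\cap I|}\,(-\sigma_i\sigma_j)\prod_{k<l}(u_l-u_k)^{\beta\sigma_k\sigma_l/2},$$
where $C(D,U)>0$ does not depend on $\sigma$.

The points of $U$ strictly between $a$ and $b$ form either $U\cap I$ or $U\cap J$, and the cardinalities of these two sets have the same parity. Hence $(-1)^{|U\cap I|}=-(-1)^{i+j}$. The sum over $\sigma$ is therefore $C(D,U)/2$ times the left side of \eqref{ineq} with $A=\{i,j\}$, and it is nonnegative. The terms with $U=\{a,b\}$ are strictly positive. This proves \eqref{ray}.

The polynomials $P$ and $P_a$ have degrees $N$ and $N-1$, and all their coefficients are positive. By \eqref{ray}, they have no common real zero. Let $\mathcal W\subset(0,\infty)^E$ be the set of weights for which their zeros are real, simple and strictly interlacing. This set is open. It is also closed, since at a limit point the zeros are real and interlace weakly, and no zero is common.

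Finally, $\mathcal W$ is not empty. Enumerate $I$ and $J$ separately, and give the $i$-th point of each the weight $\delta^i$. Write $\kappa(k)=k(k+1)/2$. As $\delta\to0$, the coefficient of $z^k$ has order $\delta^{\kappa(k)+\kappa(N-k)}$ in $P$, and order $\delta^{\kappa(k)+\kappa(N-1-k)}$ in $P_a$. Successive ratios of coefficients then have different orders of magnitude. So for small $\delta$ the zeros are real and simple, and they are asymptotic to minus these ratios. The zeros of $P$ have orders $\delta^{N+1-2k}$, $1\leq k\leq N$. Those of $P_a$ have orders $\delta^{N-2k}$, $1\leq k\leq N-1$. They interlace.

By connectedness, $\mathcal W=(0,\infty)^E$. The zeros of $P$ are thus real, and they are negative because its coefficients are positive.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We first treat weights supported by a finite set $E$. For $\zeta\in\C^E$, put
$$F(\zeta)=\sum_{S\subset E,\ |S|=N}\Delta(S)\exp\Big(\sum_{x\in S}\zeta_x\Big).$$
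Proposition \ref{arc} says that
\begin{equation}\label{flat}
F(u+iv1_I)\neq0\qquad\text{for all }u\in\R^E,\ |v|<\pi,\text{ and all arcs }I.
\end{equation}

Let $u,\theta\in\R^E$, and suppose that $\theta$ has cyclic variation $V<2\pi$. We must show that $F(u+i\theta)\neq0$. Adding a constant to $\theta$ only changes the argument of $F$, so we may assume that $\min\theta=0$.

We have $\theta=\int_0^\infty1_{\{\theta>t\}}\,dt$. Each set $\{\theta>t\}$ is a union of maximal arcs, and $V$ is twice the integral of the number of these arcs. Hence
$$\theta=\sum_{k=1}^r\alpha_k1_{I_k},\qquad\alpha_k>0,\qquad\sum_{k=1}^r\alpha_k=V/2<\pi,$$
for some arcs $I_1,\dots,I_r$.

Choose smooth functions $\chi_1,\dots,\chi_r$ on the unit circle with disjoint supports, values in $[0,\pi)$, and mean values $\alpha_1,\dots,\alpha_r$. This is possible because $\sum_k\alpha_k<\pi$. Let $\omega_k$ be holomorphic in the unit disc and continuous on its closure, with $\Re\omega_k=\chi_k$ on the circle and $\omega_k(0)=\alpha_k$. For $t\in[0,1]$, consider
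$$G_t(z)=F\Big(u+it\sum_{k=1}^r\omega_k(z)1_{I_k}\Big),\qquad|z|\leq1.$$
If $|z|=1$, the imaginary part of the argument of $F$ is $t\chi_k(z)1_{I_k}$ for a single index $k$. By \eqref{flat}, $G_t$ has no zero on the unit circle. The number of its zeros in the disc is therefore independent of $t$. Since $G_0$ is a positive constant, that number is zero. In particular $F(u+i\theta)=G_1(0)\neq0$.

Now let $\mu$ be arbitrary. We absorb $e^{\Re\varphi}$ into $\mu$ and put $\theta=\Im\varphi$. We may assume that $\VV(\theta)>0$. Define
$$M(z)=\int\prod_{j<k}|x_j-x_k|^\beta\prod_{j=1}^Ne^{z\theta(x_j)}\mu(dx_j).$$
If $\mu$ has finite support, we have just shown that $M$ has no zero in the strip $|\Im z|<2\pi/\VV(\theta)$.

Suppose next that $\mu$ is finite and compactly supported. Its image under $x\mapsto(x,\theta(x))$ is a weak limit of finitely supported measures carried by the graph of $\theta$; for instance, one can use empirical measures. The corresponding functions $M$ converge locally uniformly. A general $\mu$ is an increasing limit of finite, compactly supported measures, and the convergence of $M$ is again locally uniform. Since $M(0)>0$, Hurwitz's theorem shows in both steps that $M$ has no zero in the strip. The strip contains $z=i$, which proves the theorem. \qed

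\section{Determinants and the rate of convergence: proof of Theorems \ref{det} and \ref{clt}}

\subsection{Proof of Theorem \ref{det}}

We use the following form of the Lax conjecture \cite{HVi,LPR}. Let $h$ be a real homogeneous polynomial of degree $N$ in three variables, and let $e=(1,1,1)$. Suppose that $h(e)=1$ and that $t\mapsto h(x+te)$ has only real zeros for every $x\in\R^3$. Then $h(x)=\det(x_1K_1+x_2K_2+x_3K_3)$ for real symmetric $N\times N$ matrices whose sum is the identity.

(a) Let $h(z)=\E\prod_kz_k^{\NN(I_k)}$. Take $x\in\R^3$ and $\Im t>0$, and put $\varphi=\log(x_k+t)$ on $I_k$. Then $\Im\varphi$ takes its values in $(0,\pi)$. Since there are only three arcs, its cyclic variation is twice the difference between its maximum and its minimum. This is less than $2\pi$, so $h(x+te)\neq0$ by Theorem \ref{main}. By conjugation, the same holds for $\Im t<0$. The Lax conjecture now gives the matrices $K_k$.

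The polynomial $h$ is positive on $(0,\infty)^3$, and $\sum_kx_kK_k$ is the identity at $x=e$. So this matrix is positive definite on the whole orthant, and each $K_k$ is positive semidefinite. Taking $I_1=I$, $z_1=1-\xi$ and $z_2=z_3=1$ gives \eqref{fred}. The eigenvalues of $K_1$ are the parameters of the Bernoulli variables.

(b) Let $p_1(t)\geq\dots\geq p_N(t)$ be the eigenvalues of $K_{(t,\infty)}$. By \eqref{fred}, they are determined by the law of $\NN((t,\infty))$ and depend continuously on it. So each $p_k$ is right-continuous and has limits $1$ at $-\infty$ and $0$ at $+\infty$.

For $t<t'$, apply (a) with $I_1=(t',\infty)$ and $I_2=(t,t']$. The eigenvalues of $K_1$ are the $p_k(t')$, and those of $K_1+K_2$ are the $p_k(t)$. Since $K_2\geq0$, we get $p_k(t')\leq p_k(t)$.

We can therefore choose independent variables $Y_k$ with $\PP(Y_k>t)=p_k(t)$. For each $t$, the number of $Y_k$ above $t$ has the same law as $\NN((t,\infty))$. Since $\{\lambda_k>t\}=\{\NN((t,\infty))\geq k\}$, the claim follows.

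(c) Suppose first that $\mu$ is supported in $[-A,A]$, and let $\Im t>0$. Put $\varphi(x)=\log(t-x)$ on $[-A,A]$, and extend $\varphi$ continuously by constants. Then $\Im\varphi$ is monotone, and its range has length less than $\pi$. Theorem \ref{main} gives $\E\prod_j(t-\lambda_j)\neq0$. For general $\mu$, restrict it to $[-A,A]$ and let $A\to\infty$. The monic polynomials converge, so the zeros of the limit are real. \qed

\subsection{Proof of Theorem \ref{clt}}

After rescaling $\varphi$, we may assume that $V=2$. The variable $X$ is bounded, say $|X|\leq K$. By Theorem \ref{main}, $M(z)=\E e^{zX}$ has no zero in $|\Im z|<\pi$. Put $H=\log|M|$ and $g=M'/M$. We first show that
\begin{equation}\label{pick}
\Im g(z)\geq0\qquad\text{for }0<\Im z<\pi.
\end{equation}

Fix $y_*\in(0,\pi)$. On the strip $0\leq y\leq y_*$, consider
$$f(x+iy)=H(x+iy)-H\big(x+i(2y_*-y)\big).$$
The first term is harmonic and the second $H$ is subharmonic, so $f$ is superharmonic. It vanishes for $y=y_*$. It is nonnegative for $y=0$, because $|M(x+iv)|\leq M(x)$ for all real $v$.

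We have $H(z)\leq K|\Re z|$ everywhere, and $H(x)\geq-K|x|$ for real $x$. Apply Harnack's inequality to $K(|x|+1)-H$ on the rectangle $|\Re z-x|<1$, $|\Im z|<\pi$. This gives $f\geq-C(1+|x|)$ on the strip. By the Phragm\'en--Lindel\"of principle, $f\geq0$. Differentiating at $y=y_*$ gives $\partial_yH(x+iy_*)\leq0$. Since $\partial_yH=-\Im g$, this proves \eqref{pick}.

The function $w\mapsto g(\log w)$ is holomorphic on $\C\setminus(-\infty,0]$ and has nonnegative imaginary part on $\HH$. On $(0,\infty)$ it is real and bounded by $K$. By the integral representation of such functions \cite[Theorem 6.2]{SSV},
$$g(\log w)=c+\int_{(0,\infty)}\frac{w}{w+r}\,\tilde\nu(dr)$$
for some $c\in\R$ and some finite positive measure $\tilde\nu$. Substituting $p=1/(1+r)$ and integrating in $z=\log w$ gives \eqref{rep}.

Let $\psi_p(z)=\log(1-p+pe^z)-pz$ be the logarithmic Laplace transform of a centered Bernoulli variable. Then
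$$\log\E e^{z(X-\E X)}=\int\psi_p(z)\,\nu(dp),\qquad v:=\Var X=\int p(1-p)\,\nu(dp).$$
For real $z$ we have $\psi_p(z)\leq p(1-p)(e^{|z|}-1-|z|)$, and so
\begin{equation}\label{benn}
\log\E e^{z(X-\E X)}\leq v\,(e^{|z|}-1-|z|).
\end{equation}
The usual Chernoff bound turns \eqref{benn} into Bernstein's inequality, which is \eqref{bern} for $V=2$.

For real $|t|\leq1$, we have $|\psi_p(it)+p(1-p)t^2/2|\leq Cp(1-p)|t|^3$ with an absolute constant $C$. Integrating against $\nu$, we find an absolute $t_0>0$ such that
$$\big|\E e^{it(X-\E X)}-e^{-vt^2/2}\big|\leq Cv|t|^3e^{-vt^2/4},\qquad|t|\leq t_0.$$
Esseen's smoothing inequality \cite[Chapter XVI]{Fe} then bounds the left side of \eqref{be} by an absolute constant times $v^{-1/2}$. \qed

\subsection{Proof of Corollary \ref{lim}}

We may again assume that $V=2$. Suppose that $\Var X_N\to\infty$ along a subsequence. Then \eqref{be} shows that $\PP(|X_N|\leq A)\to0$ along it for every $A$, which contradicts tightness. So the variances are bounded. Then $X_N-\E X_N$ is tight, and the means are bounded too.

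By \eqref{benn}, $\sup_N\E e^{xX_N}<\infty$ for every real $x$. Hence the means and variances converge to those of $X$, and $\E e^{zX_N}\to\E e^{zX}$ locally uniformly. The absence of zeros and the bounds \eqref{bern} and \eqref{be} pass to the limit.

For indicators of intervals, $\E(1-\xi)^X$ is a locally uniform limit of polynomials that equal $1$ at $0$ and have all their zeros in $[1,\infty)$. By Laguerre's theorem on such limits, it has the form \eqref{LP}. \qed

\section{Concluding remark about the unit circle}\label{circle}

The Cayley transform $z=(x+i)/(x-i)$ satisfies
$$|z-z'|=\frac{2|x-x'|}{\sqrt{(1+x^2)(1+x'^2)}}.$$
It therefore maps the ensembles \eqref{ens} to $\beta$-ensembles on the unit circle, and the weight \eqref{cauchy} to the circular Jacobi weight. After a rotation, every $\beta$-ensemble on the circle arises in this way. Theorem \ref{main}, Theorem \ref{det}(a) and Theorem \ref{clt} thus hold on the circle, where $\VV$ is the ordinary total variation.

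The analogue of Theorem \ref{det}(c) extends Szeg\H{o}'s theorem on the zeros of orthogonal polynomials. If $|t|>1$, the function $z\mapsto\arg(t-z)$ has total variation $4\arcsin(1/|t|)<2\pi$ on the circle. So, for every $\beta\geq1$ and every weight, all the zeros of $\E\prod_j(t-z_j)$ lie in the closed unit disc.

The circle also gives a simple example showing that the variation in Theorem \ref{main} cannot be replaced by the oscillation. Take $N=2$, the uniform weight on $\{1,i,-1,-i\}$, and $A=\{1,-1\}$. Then $\E z^{\NN(A)}$ is proportional to
$$z^2+2^{2-\beta/2}z+1.$$
For $\beta>2$ its zeros are not real, so neither \eqref{fred} for two arcs nor Theorem \ref{det}(a) for four arcs can hold. As $\beta\to\infty$, the zeros tend to $\pm i$. The corresponding function $\Im\varphi=(\arg z)1_A$ has total variation $4|\arg z|$, which decreases to $2\pi$. The bound of Theorem \ref{main} is therefore approached by this example as well.

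\end{document}
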